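# The growth constant and the limit shape of higher-dimensional partitions

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

Fix $d\ge1$, and put $D=d+1$ and $\mathbb N=\{0,1,\dots\}$. A *$d$-dimensional partition of $n$* is a down-set $\lambda\subset\mathbb N^D$ with $n$ elements. Let $p_d(n)$ be the number of these, and let $\hat\lambda=\lambda+[0,1)^D$. For $d=3$ they are the solid partitions.

**Previous results.** For $d=1,2$, the asymptotics of $p_d(n)$ are due to Hardy–Ramanujan and Wright, and the limit shapes are known [V, CK]. For $d\ge3$, Bhatia, Prasad and Arora [BPA] showed that $\log p_d(n)=\Theta(n^{d/D})$. The best known bounds are
$$\frac{D\log 2}{(D!)^{1/D}}<\liminf_n\frac{\log p_d(n)}{n^{d/D}}\le\limsup_n\frac{\log p_d(n)}{n^{d/D}}\le\min\{D\,\zeta(D)^{1/D},\,7200\}.$$
They are due to Yeliussizov [Y] (see also [DPSTT]) and, for the constant 7200, to Oganesyan [O].

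The existence of the limit is stated as an open problem in [Y, Remark 2], and again in 2026 in [M]. Simulations that assume it give about $1.82$ for $d=3$ [DG, M]. Variational principles for stepped hypersurfaces are known on bounded domains [CKP, She, L]. To my knowledge, no limit shape theorem was known for partitions of $n$ when $d\ge3$.

**New results.**

**Theorem 1.** For every $d\ge1$ there is a permutation-invariant set $A_d\subset\mathbb R_{\ge0}^D$, with convex complement in the orthant and volume $V\in(0,\infty)$, such that:

(a) The limit $c_d=\lim_n n^{-d/D}\log p_d(n)$ exists and equals $DV^{1/D}$.

(b) Let $N=(n/V)^{1/D}$. For each $\varepsilon>0$ there is $c>0$ such that, for large $n$, a uniform partition $\lambda$ of $n$ satisfies
$$\mathbb P\big(\operatorname{vol}(N^{-1}\hat\lambda\,\triangle\,A_d)>\varepsilon\big)\le e^{-cn^{d/D}}.$$

**Theorem 2.** Let $G$ be any group of permutations of the $D$ coordinates. The number of $G$-invariant partitions of $n$ is $\exp((c_d/|G|+o(1))n^{d/D})$. A uniform $G$-invariant partition of $n$ satisfies Theorem 1(b) with the same $A_d$.

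Next, let $B_d(n)$ count the partitions contained in $\{0,\dots,n-1\}^D$. Project $(0,1)^D$ and its middle section $\{\sum x_i=D/2\}$ along the main diagonal onto $\{x_D=0\}$. Call the images $R$ and $O$. For $d=3$ they are, up to an affine map, a rhombic dodecahedron and an octahedron.

The *arctic octahedron conjecture* of Linde, Moore and Nordahl [LMN] says that a typical boxed solid partition is frozen outside $nO$. It predicts $n^{-3}\log B_3(n)\to s_*|O|$, where $s_*$ is the free-boundary entropy per tile. In the notation of [WMDB], this reads $\sigma_{\rm free}/\sigma_{\rm fixed}=3/2$, and simulations there gave $1.48(3)$.

**Theorem 3.** The conjecture is false. For every $d\ge3$,
$$\liminf_n n^{-d}\log B_d(n)>s_*|O|.$$
Moreover, there is $\delta>0$ such that, for large $n$, the following holds with probability at least $1-e^{-\delta n^d}$. At some point outside $nO$, the height of a uniform boxed partition differs by more than $\delta n$ from that of the half-cube $\{\sum x_i<Dn/2\}$.

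**Theorem 4.** (a) For $d\ge2$, the section $A_d\cap\{x_1=0\}$ is $A_{d-1}$. In particular, the solid-partition shape meets each coordinate hyperplane in the plane-partition shape of [CK].

(b) $\lim_{d\to\infty}c_d=e\log2$.

We do not obtain a closed form for $c_d$. Its comparison with MacMahon's conjectured constant for $3\le d\le6$ also remains open.

**Method.** Di Francesco and Reshetikhin [DR] studied lozenge tilings with a free boundary. Their idea is that a free boundary settles on one deterministic profile, so free and fixed boundaries can be exchanged at no cost in entropy, for example by reflection.

We apply this idea inside a partition. Cutting its surface into cells with free boundaries gives an upper bound. For almost every value of an external field, a free cell settles on a plane. The cells can therefore be glued back together, which gives the matching lower bound. Theorem 2 uses their reflection principle directly.

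The set $A_d$ is a Wulff shape, as anticipated by [Shl, CK]. The function $\Psi$ below plays the role of the Ronkin function of [KOS]. The gluing lemma follows the method of [CKP, She]. The proofs of Theorems 1 and 2 are self-contained. Theorems 3 and 4(b) each use one cited result, stated where it is needed.

## 2. Height functions

Write $\mathbf 1=(1,\dots,1)\in\mathbb R^D$, $\rho(x)=\max_i x_i$ and $H_0(x)=\min_i x_i$. The norm $\|\cdot\|$ is the sup norm. Let $\Delta=\{\nu\in\mathbb R^D_{\ge0}:\sum\nu_i=1\}$.

A function $H:\mathbb R^D\to\mathbb R$ is *admissible* if it is nondecreasing in each coordinate and $H(x+t\mathbf 1)=H(x)+t$. A *height function* is a map $h:\mathbb Z^D\to\mathbb Z$ with the same properties for integer $t$. Both satisfy $H(x)-H(x')\le\rho(x-x')$, so both are 1-Lipschitz.

Admissible functions are exactly the Lipschitz functions with $\nabla H\in\Delta$ a.e. They are closed under max and min. If $H$ is admissible, then $H^N(x)=\lfloor NH(x/N)\rfloor$ is a height function.

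We identify $\mathbb R^d$ with $\{x_D=0\}\cong\mathbb R^D/\mathbb R\mathbf 1$, and we usually view these functions on $\mathbb R^d$ or $\mathbb Z^d$. Put $\nabla h(y)=(h(y+e_i)-h(y))_{i\le d}\in\{0,1\}^d$. We use three elementary facts.

**Locality.** A map $h:\mathbb Z^d\to\mathbb Z$ is a height function if and only if $h(y)\le h(y+e_i)$ for $i\le d$ and $h(y+e_1+\dots+e_d)\le h(y)+1$, for all $y$.

**Extension.** Suppose an integer-valued $f$ on a finite subset of $\mathbb Z^d$ satisfies $f(y)-f(z)\le\rho(y-z)$. Then it extends to the height function $\min_z(f(z)+\rho(\cdot-z))$.

**Compactness.** For $\varphi\in C_c^\infty(\mathbb R^d;\mathbb R^d)$ put
$$\langle\varphi,h\rangle_N=N^{-d}\sum_{y\in\mathbb Z^d}\varphi(y/N)\cdot\nabla h(y).$$
If $h_N(0)=O(N)$, then by Arzelà–Ascoli the functions $h_N(\lfloor Nx\rfloor)/N$ have locally uniform subsequential limits $H'$. These are admissible. Summation by parts gives $\langle\varphi,h_N\rangle_N\to\int\varphi\cdot\nabla H'$ along the subsequence. On a connected open set, these integrals for a suitable countable family of $\varphi$ determine $H'$ up to a constant.

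A partition $\lambda$ has height function $h_\lambda(x)=\max\{t\in\mathbb Z:x-t\mathbf 1\in\mathbb N^D\setminus\lambda\}$. Then $\lambda=\{x\in\mathbb N^D:h_\lambda(x)<0\}$, and $(H_0-h_\lambda)(y)$ counts the cells of $\lambda$ on the line $y+\mathbb Z\mathbf 1$. Hence
$$|\lambda|=\sum_{y\in\mathbb Z^d}(H_0-h_\lambda)(y),\qquad 0\le H_0-h_\lambda\le|\lambda|^{1/D}.\tag{1}$$

Conversely, every height function $h$ equal to $H_0$ off a finite subset of $\mathbb Z^d$ comes from a partition. Indeed, $h(x)\le h(x+T(\mathbf 1-e_i))=x_i$ for large $T$, so $h\le H_0$.

## 3. Cells with free boundaries

Let $Q_m=\{0,\dots,m\}^d$. Let $\mathcal P_m$ be the set of *patterns*: restrictions to $Q_m$ of height functions with $h(0)=0$. No boundary condition is imposed. For $a\in\mathbb R^d$ put
$$J(h)=\sum_{y\in\{0,\dots,m-1\}^d}\nabla h(y),\qquad F_m(a)=\sum_{h\in\mathcal P_m}e^{-a\cdot J(h)}.$$

**Lemma 5 (cutting).** The limit $\Psi(a)=-\lim_m m^{-d}\log F_m(a)$ exists and is concave and Lipschitz. For a cube $\Lambda\subset\mathbb R^d$ and continuous $b:\mathbb R^d\to\mathbb R^d$,
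$$\limsup_N N^{-d}\log\sum_{\nabla h}\exp\Big(-\sum_{y\in N\Lambda\cap\mathbb Z^d}b(y/N)\cdot\nabla h(y)\Big)\le-\int_\Lambda\Psi(b(y))\,dy.\tag{2}$$
The outer sum is over the distinct restrictions of gradients of height functions to $N\Lambda\cap\mathbb Z^d$.

*Proof.* Fix $m$ and tile $\mathbb Z^d$ by translates of $\{0,\dots,m-1\}^d$. The gradient on each tile is determined by a pattern. Choosing these patterns independently can only increase the sum. Tiles meeting the boundary contribute a factor $e^{O(N^{d-1})}$. Replacing $b$ by a constant on each tile costs $e^{o(N^d)}$. So the left side of (2) is at most $\int_\Lambda m^{-d}\log F_m(b(y))\,dy$.

A pattern in $\mathcal P_N$ is determined by its gradient on $\{0,\dots,N-1\}^d$ up to $e^{O(N^{d-1})}$ choices. Taking $b=a$ and $\Lambda=[0,1)^d$ therefore gives $\limsup_N N^{-d}\log F_N(a)\le m^{-d}\log F_m(a)$ for all $m$. So the limit exists.

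The functions $m^{-d}\log F_m$ are convex, uniformly Lipschitz and uniformly bounded at $0$. Letting $m\to\infty$ finishes the proof. ∎

**Lemma 6 (a free cell settles on a plane).** Suppose $\Psi$ is differentiable at $a$, with gradient $v$. Sample $h\in\mathcal P_m$ with probability $e^{-a\cdot J(h)}/F_m(a)$. Then $m^{-1}\max_{Q_m}|h(y)-v\cdot y|\to0$ in probability. In particular, $(v,1-\sum v_i)\in\Delta$.

*Proof.* Take a test field $\varphi$ supported in $(0,1)^d$. By (2) with $b=a+t\varphi$,
$$\limsup_m m^{-d}\log\mathbb E\,e^{-tm^d\langle\varphi,h\rangle_m}\le\int_{(0,1)^d}\big(\Psi(a)-\Psi(a+t\varphi)\big)=-t\int\varphi\cdot v+o(t).$$
Apply Markov's inequality with small $t$ of both signs. Each fixed deviation of $\langle\varphi,h\rangle_m$ from $\int\varphi\cdot v$ then has probability at most $e^{-cm^d}$ for large $m$. By Borel–Cantelli, almost surely these quantities converge for all $\varphi$ in a countable family. Compactness and $h(0)=0$ give the claim. ∎

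For $\nu\in\Delta$, let $\mathcal P_m(\nu,\delta)$ be the set of patterns with $|h(y)-\nu\cdot y|\le\delta m$ on $Q_m$. Define
$$s(\nu)=\lim_{\delta\downarrow0}\liminf_m m^{-d}\log|\mathcal P_m(\nu,\delta)|,$$
and define $s^+$ in the same way with $\limsup$. Then $0\le s\le s^+\le\log2$. The function $s$ is upper semicontinuous, because $\mathcal P_m(\nu',\delta)\subset\mathcal P_m(\nu,2\delta)$ for $\nu'$ near $\nu$. We also have
$$s^+(\nu)\le\nu_i\log(e/\nu_i)\quad(1\le i\le D),\qquad s(\mathbf 1/D)\ge(\log2)/D.\tag{3}$$

For the first bound, a pattern is determined by its boundary values and by the set of interior $y$ with $h(y+e_i)>h(y)$. (On $\mathbb Z^d$, the step $e_D$ is $-e_1-\dots-e_d$.) Telescoping along lines shows that this set has $(\nu_i+O(\delta)+o(1))m^d$ elements. Now use $\binom Mk\le(eM/k)^k$. In particular, $s=0$ on $\partial\Delta$.

For the second bound, locality shows that $\lfloor(y_1+\dots+y_d-\xi_y)/D\rfloor$ is a height function for all choices of $\xi_y\in\{0,1\}$. It determines $\xi_y$ whenever $D$ divides $\sum y_i$.

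**Lemma 7 (gluing).** Let $H$ be admissible, $\Omega\subset\mathbb R^d$ bounded and open, and $\varepsilon>0$. There is a compact $K\subset\Omega$ such that, for large $N$, at least
$$\exp\Big(N^d\Big(\int_\Omega s(\nabla H)-\varepsilon\Big)\Big)$$
height functions equal $H^N$ off $NK$ and satisfy $|h-H^N|\le\varepsilon N$ everywhere.

*Proof.* We choose $\kappa>0$ small, and then $\delta$ much smaller than $\kappa$. Let $E\subset\Omega$ be the set of Lebesgue points of $s(\nabla H)$ at which $H$ is differentiable and all $D$ coordinates of $\nabla H$ are at least $\kappa$.

For $y\in E$ put $\nu=\nabla H(y)$. Every small enough cube $C=y+[0,r]^d$, with $r\le1$, lies in $\Omega$ and satisfies
$$|H(z)-H(y)-\nu\cdot(z-y)|\le\delta r\ \text{ on }C,\qquad\int_C s(\nabla H)\le(s(\nu)+\delta)r^d.$$
By Vitali's theorem, finitely many disjoint such cubes cover $E$ up to measure $\delta$. Let $K$ be their union. Since $s=0$ on $\partial\Delta$, we can arrange that $\sum_C s(\nu)r^d\ge\int_\Omega s(\nabla H)-\varepsilon/2$.

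In each $NC$ take a translate $Q$ of $Q_m$, with $m=\lfloor rN\rfloor-1$. Place any $g\in\mathcal P_m(\nu,\delta)$ on $Q$, adding a constant so that it agrees with $H^N$ at the lowest corner. For large $N$, both $g$ and $H^N$ are within $3\delta m$ of one affine function of slope $\nu$.

Let $Q'\subset Q$ be the set of points at distance at least $6\delta m/\kappa$ from $\partial Q$. For $w\in\mathbb R^d$ we have
$$\rho(w)-\nu\cdot w=\sum_{i\le D}\nu_i(\rho(w)-w_i)\ge\kappa\|w\|.$$
Hence the function equal to $g$ on $Q'$ and to $H^N$ on $\partial Q$ satisfies the extension condition. Extend it to $Q$. Do this in every cube, and keep $H^N$ elsewhere. By locality the result is a height function, and it is within $12\delta N/\kappa$ of $H^N$.

At most $2^{|Q\setminus Q'|}=e^{O(\delta/\kappa)m^d}$ patterns give the same function on $Q'$. So each cube provides at least $\exp(m^d(s(\nu)-O(\delta/\kappa)-o(1)))$ distinct choices. Multiply over the cubes. ∎

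Extend $\Psi$ to $\mathbb R^D$ by $\Psi(y+t\mathbf 1)=\Psi(y)+t$.

**Proposition 8.** The function $s$ is concave, $s=s^+$, and
$$\Psi(x)=\min_{\nu\in\Delta}(\nu\cdot x-s(\nu)),\qquad s(\nabla\Psi(y))=y\cdot\nabla\Psi(y)-\Psi(y)\ \text{ for a.e. }y\in\mathbb R^d.\tag{4}$$
In particular, $\Psi$ is admissible.

*Proof.* On $\mathcal P_m(\nu,\delta)$, telescoping gives $J_i=m^d(\nu_i+O(\delta))$. Hence $s^+(\nu)\le a\cdot\nu-\Psi(a)$ for all $a$ and $\nu$. Lemma 6 gives $s(\nu)\ge a\cdot\nu-\Psi(a)$ when $\nu=\nabla\Psi(a)$. This proves both identities in (4) almost everywhere. The first then holds everywhere by continuity.

For concavity, let $\nu=\theta\nu'+(1-\theta)\nu''$ with $\nu'\ne\nu''$. Let $f(0)=0$, and let $f'$ be periodic, equal to $1$ on the first fraction $\theta$ of each period and $0$ on the rest. Then $H(x)=\nu''\cdot x+f((\nu'-\nu'')\cdot x)$ is admissible. As the period tends to $0$, $H$ tends uniformly to $\nu\cdot x$, and
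$$\int_{(0,1)^d}s(\nabla H)\to\theta s(\nu')+(1-\theta)s(\nu'').$$
Lemma 7 shows that $s(\nu)$ is at least this limit.

So $s$ is concave and upper semicontinuous. The Fenchel–Moreau theorem gives $s(\nu)=\inf_a(a\cdot\nu-\Psi(a))\ge s^+(\nu)$. ∎

Put $s_*=\max s=-\Psi(0)=\lim_m m^{-d}\log|\mathcal P_m|$. This is the free-boundary entropy per tile, since there is one tile per site of $\mathbb Z^d$.

**Corollary 9.** Let $\Omega\subset\mathbb R^d$ be bounded and open with null boundary. Consider restrictions of height functions to $N\Omega\cap\mathbb Z^d$.

(a) Let $\ell$ be affine with slope $\nu\in\Delta$. The number of restrictions within $\delta N$ of $\ell^N$ is $\exp(N^d(s(\nu)|\Omega|+o(1)))$, as $N\to\infty$ and then $\delta\to0$.

(b) The number of restrictions with values $O(N)$ is at most $\exp(N^d(s_*|\Omega|+o(1)))$.

(c) The functions $s$ and $\Psi$ are symmetric in all $D$ coordinates, and $s_*=s(\mathbf 1/D)$.

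*Proof.* The lower bound in (a) is Lemma 7. For the upper bounds, cover $N\Omega$ by grid cubes of side $m=\lfloor rN\rfloor$. On each cube, record a pattern and one of $O(N)$ additive constants. In (a), interior cubes carry patterns from $\mathcal P_m(\nu,3\delta/r)$. Boundary cubes contribute $\exp(o_r(1)N^d)$. Let $N\to\infty$, then $\delta\to0$, then $r\to0$, using $s^+=s$.

A permutation of the coordinates preserves the class of height functions and acts on $\mathbb Z^D/\mathbb Z\mathbf 1$ as a lattice automorphism. So (a) gives the symmetry. Concavity then puts the maximum at $\mathbf 1/D$. ∎

## 4. Proof of Theorem 1

Define
$$A_d=\{x\in\mathbb R_{\ge0}^D:\Psi(x)<0\}.$$
It is symmetric, and its complement in the orthant is convex.

Let $w=\rho(x)-H_0(x)$ and $t=\min_i\nu_i$. By (3),
$$\nu\cdot x-s(\nu)\ge H_0(x)+tw-t\log(e/t)\ge H_0(x)-e^{-w}.$$
Taking $\nu=e_i$ in (4) gives $\Psi\le H_0$. Hence
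$$0\le H_0-\Psi\le e^{-(\rho-H_0)}.\tag{5}$$
Integrating along diagonal lines gives $V=\operatorname{vol}A_d=\int_{\mathbb R^d}(H_0-\Psi)<\infty$. By (3), $A_d$ contains the simplex $\{x\ge0:\sum x_i<\log2\}$, so
$$V\ge(\log2)^D/D!.\tag{6}$$

In this section and the next, $n=VN^D$. Thus $DV^{1/D}n^{d/D}=DVN^d$.

### 4.1 Lower bound

We prove this for $G$-invariant partitions; Theorem 1 needs only trivial $G$. The hyperplanes $x_i=x_j$ cut space into open chambers, which $G$ permutes freely. Let $\mathcal C$ be the union of one chamber from each orbit.

For $\theta>0$ put $H=\min(H_0,\Psi+\theta)$, $u=H_0-H$ and $\Omega=\{u>0\}$. By (5), $\Omega$ is bounded. Also $V_\theta=\int u$ satisfies $V_\theta<V$ and $V_\theta\to V$ as $\theta\to0$.

Since $y\cdot\nabla H_0=H_0$ a.e., (4) gives $s(\nabla H)=u-y\cdot\nabla u+\theta$ a.e. on $\Omega$. Integrating by parts and using symmetry,
$$\int_{\Omega\cap\mathcal C}s(\nabla H)=\frac1{|G|}\int_\Omega s(\nabla H)\ge\frac{DV_\theta}{|G|}.$$

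Apply Lemma 7 on $\Omega\cap\mathcal C$. Copy each modification of $H^N$ to the images of $NK$ under $G$. These images are at distance of order $N$ from each other, so we obtain $G$-invariant height functions equal to $H_0$ off $N\Omega$.

This gives at least $\exp(N^d(DV_\theta/|G|-\varepsilon))$ invariant partitions. They lie in a box of side $O(N)$. For small $\varepsilon$, (1) shows that their sizes are at most $V'N^D$ for some $V'<V$.

Keep those of the most frequent size, losing a factor of at most $n$. To raise the size to exactly $n$, use the map
$$\lambda\mapsto(\lambda+\mathbf 1)\cup\big(\{0,\dots,M-1\}^D\setminus\{1,\dots,M-1\}^D\big),$$
where $M\equiv1\pmod D$ is of order $N$ and large enough for the box to contain $\lambda+\mathbf 1$. It adds $O(N^d)$ cells, and the number added is $1$ modulo $D$. After between $1$ and $D$ applications, the size is congruent to $n$ and still less than $n$. Now lengthen all $D$ coordinate axes equally to reach size $n$.

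These operations are injective and preserve invariance. Letting $\varepsilon\to0$ and then $\theta\to0$ gives
$$\#\{G\text{-invariant partitions of }n\}\ge\exp\big((DV/|G|-o(1))N^d\big).\tag{7}$$

### 4.2 Removing the tails

The next lemma uses the corner encoding of [AY, Y].

**Lemma 10.** For $\alpha\ge0$ and $\beta>0$, the number of partitions $\mu$ with $|\mu|\le n$ and $|\mu\cap\{x_1=0\}|\le k$ is at most $\exp(\alpha k+d\beta n+2e^{-\alpha}\beta^{-d})$.

*Proof.* For $z\in\mathbb N^d$ let $\pi(z)=\#\{t:(z,t)\in\mu\}$ and $a(z)=\pi(z)-\max_{i\le d}\pi(z+e_i)$. The array $a$ determines $\pi$ by backward recursion.

Since $0\le a(z)\le\pi(z)-\pi(z+e_i)$, telescoping gives $\sum a(z)\le k$ and $\sum(z_i+1)a(z)\le n$ for each $i$. So the count is at most
$$e^{\alpha k+d\beta n}\prod_z\big(1-e^{-\alpha-\beta\sum_i(z_i+1)}\big)^{-1}.$$
The logarithm of the product is $\sum_{j\ge1}j^{-1}e^{-j\alpha}(e^{j\beta}-1)^{-d}\le\zeta(D)e^{-\alpha}\beta^{-d}$. ∎

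Fix $L>2$, and put $M=\lceil LN\rceil$ and $\lambda'=\lambda\cap[0,M)^D$. A partition $\lambda$ of $n$ is determined by $\lambda'$ and the $D$ partitions $\mu^i=\{x\in\mathbb N^D:x+Me_i\in\lambda\}$. Slices of $\lambda$ decrease in size, so $|\mu^i\cap\{x_i=0\}|\le n/M$.

Apply Lemma 10 with $\alpha=D\log L$ and $\beta=1/(LN)$. On partitions of $n$, we find that
$$\lambda\mapsto\lambda'\ \text{ is at most }\exp\big(CN^d(\log L)/L\big)\text{-to-one},\tag{8}$$
where $C$ depends only on $d$.

### 4.3 Upper bound

Let $\Lambda=[-2L,2L]^d$. The function $u=H_0-h_{\lambda'}$ is supported in $\{\|y\|<M\}$. Summation by parts gives $\sum_y y\cdot\nabla u(y)=-d\sum_y u(y)=-d|\lambda'|$. Also $y\cdot\nabla H_0(y)=H_0(y)$ off finitely many hyperplanes. Since $|\lambda'|\le n$,
$$\sum_{y\in N\Lambda}\frac yN\cdot\nabla h_{\lambda'}(y)\le N^d\Big(\int_\Lambda H_0+dV+o(1)\Big).\tag{9}$$
Thus the size constraint acts as the slowly varying field $b(y)=y$.

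Fix a test field $\varphi$ and $\delta\ge0$. Let $\mathcal B$ be the set of partitions of $n$ with
$$\langle\varphi,h_\lambda\rangle_N\le\int\varphi\cdot\nabla\Psi-\delta.$$
By (1), the cells of $\lambda$ on the line through $y$ have all coordinates at most $n^{1/D}+2\|y\|$. So, for $L$ large in terms of $\varphi$, we have $\langle\varphi,h_{\lambda'}\rangle_N=\langle\varphi,h_\lambda\rangle_N$.

Apply (2) with $b(y)=y+t\varphi(y)$, where $t>0$. Distinct $\lambda'$ give distinct terms. By (9), each term coming from $\mathcal B$ is at least
$$\exp\Big(-N^d\Big(\int_\Lambda H_0+dV+t\int\varphi\cdot\nabla\Psi-t\delta+o(1)\Big)\Big).$$
Combine this with (8) and let $L\to\infty$:
$$\limsup_n N^{-d}\log|\mathcal B|\le DV-t\delta+\int\big(\Psi(y)+t\varphi\cdot\nabla\Psi-\Psi(y+t\varphi)\big)\,dy.\tag{10}$$

With $\varphi=0$ and $\delta=0$, the set $\mathcal B$ contains all partitions of $n$. Together with (7), this proves Theorem 1(a).

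### 4.4 The limit shape

The integral in (10) is $o(t)$ by dominated convergence. Use both $\varphi$ and $-\varphi$, with $t$ small. For every $\varphi$ and $\delta>0$ we obtain $c>0$ such that, for large $n$,
$$\mathbb P\Big(\Big|\langle\varphi,h_\lambda\rangle_N-\int\varphi\cdot\nabla\Psi\Big|\ge\delta\Big)\le e^{-cN^d}.\tag{11}$$

Let $\varphi_1,\varphi_2,\dots$ be a countable family as in the compactness statement. Consider any sequence of partitions with $n\to\infty$ and $\langle\varphi_i,h_\lambda\rangle_N\to\int\varphi_i\cdot\nabla\Psi$ for all $i$.

Every subsequential limit of the rescaled heights has the form $\Psi+c_0$. By (1) and Fatou's lemma, $H_0-\Psi-c_0$ is nonnegative and integrable. By (5), this forces $c_0=0$. Hence every $x\in A_d$ eventually lies in $N^{-1}\hat\lambda$. Both sets have volume $V$, so the volume of their symmetric difference tends to $0$.

Consequently, for each $\varepsilon>0$ there is $j$ with the following property. If $n\ge j$ and the deviations for $\varphi_1,\dots,\varphi_j$ are all less than $1/j$, then $\operatorname{vol}(N^{-1}\hat\lambda\triangle A_d)\le\varepsilon$. A union bound using (11) proves Theorem 1(b). ∎

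## 5. Reflection: proof of Theorem 2

Let $W\subset\mathbb N^D$ be the set of points with two equal coordinates. Each set $\lambda\cap\{x_i=x_j\}$ is a down-set in a copy of $\mathbb N^{D-1}$, of size at most $n$.

For $d\ge2$, apply Lemma 10 in dimension $d-1$ with $\alpha=0$ and $\beta=n^{-1/d}$. It bounds the number of possible traces $\lambda\cap W$ by $\exp(O(n^{(d-1)/d}))$. For $d=1$ there are at most $n+1$ traces. In both cases the number is $e^{o(N^d)}$.

Let $\mathcal B$ be any family of $G$-invariant partitions of $n$. It has a subfamily $\mathcal B'$ with a common trace $T$ and $|\mathcal B'|\ge|\mathcal B|e^{-o(N^d)}$. Given any tuple $(\lambda^g)_{g\in G}$ of members of $\mathcal B'$, form
$$\mu=T\cup\bigcup_{g\in G}(\lambda^g\cap g\mathcal C).$$

Any two lattice points $x$ and $x+e_i$ lie in a common closed chamber. On that chamber $\mu$ agrees with a single $\lambda^g$. So $\mu$ is a partition.

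By invariance, $|\mu|=n$ and $\mu$ determines the tuple. Moreover, $\operatorname{vol}(N^{-1}\hat\mu\triangle A_d)$ is the average of the same quantities for the $\lambda^g$, because it is a sum over unit cells and $A_d$ is symmetric.

Taking for $\mathcal B$ all invariant partitions of $n$ gives $|\mathcal B|^{|G|}\le p_d(n)e^{o(N^d)}$, which matches (7). Taking those at distance more than $\varepsilon$ from $A_d$, Theorem 1(b) gives $|\mathcal B|^{|G|}\le e^{(DV-c+o(1))N^d}$ for some $c>0$. Comparing with (7) completes the proof. ∎

## 6. Boxed partitions: proof of Theorem 3

We have $R=\{\rho-H_0<1\}$. A partition lies in the box of side $n$ exactly when its height function equals $H_0$ off $nR$. Indeed, the box projects into $nR$, while a partition that leaves the box contains some $ne_i$.

By Lemma 7, every admissible $H$ equal to $H_0$ off $R$ therefore satisfies
$$\liminf_n n^{-d}\log B_d(n)\ge\int_R s(\nabla H).\tag{12}$$

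Let $\ell(x)=D^{-1}\sum x_i-\frac12$. The half-cube has height function
$$H_\flat=\min\big(H_0,\max(\ell,\rho-1)\big).$$
Its gradient is $\mathbf 1/D$ on $O=\{\rho-1<\ell<H_0\}$, and is a vertex of $\Delta$ almost everywhere else. So $\int_R s(\nabla H_\flat)=s_*|O|$. This and (12) hold for all $d\ge1$.

We now use the following result.

> **Theorem** (Lammers [L, Theorem 9.1]; see also [She]). For $d\ge2$, the surface tension of this model is strictly convex on the interior of the simplex of slopes.

Lammers's height function is $\sum x_i-Dh$. The surface tension is minus the entropy per site of height functions on a large cube with rounded linear boundary values. By Lemma 7, in whose proof the direction of rounding plays no role, and Corollary 9(a), it equals $-s$.

Put $\nu^*=\frac12(\mathbf 1/D+e_D)$. Then
$$s(\nu^*)>s_*/2.\tag{13}$$
Otherwise, since $s(e_D)=0$, the concave function $s$ would be affine on the segment from $\mathbf 1/D$ to $e_D$, contradicting strict concavity.

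We gain entropy by bevelling $H_\flat$ near one face of $O$. Let $y^0=\frac D{2d}(1,\dots,1)\in\mathbb R^d$. Then $\ell(y^0)=0$ and $\rho(y^0)<1$, and $H_0=0$ near $y^0$. For small $r,\gamma>0$ define on $\mathbb R^d$
$$U(y)=\tfrac12\ell(y)+\gamma(|y-y^0|_2-r),\qquad H=\min\big(H_0,\max(\min(\ell,U),\rho-1)\big).$$
The slope of $U$ is $\nu^*+O(\gamma)$, so $U$ and $H$ are admissible.

Let $S$ be the Euclidean ball of radius $r$ about $y^0$. Off $S$ we have $U\ge\ell/2$. Where $\ell\le0$, this gives $U\ge\ell$. Where $\ell>0$, both $U$ and $\ell$ exceed $0\ge H_0$. So $H=H_\flat$ off $S$. On $S$ we have $H_\flat=\min(0,\ell)$ and $H=\min(0,\ell,U)$.

The linear function $f(\nu)=Ds_*\nu_1$ agrees with $s$ at $\mathbf 1/D$ and at $e_D$, and $f(\nu^*)=s_*/2$. Since $H-H_\flat$ vanishes off $S$, we have $\int_S f(\nabla H)=\int_S f(\nabla H_\flat)$. Therefore
$$\int_R s(\nabla H)-s_*|O|=\int_{S\cap\{U<\min(0,\ell)\}}(s-f)(\nabla U).$$
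The domain of integration contains a neighbourhood of $y^0$. The concave function $s$ is continuous at the interior point $\nu^*$, so by (13) the integrand is positive for small $\gamma$. Now (12) proves the first claim.

For the second claim, count the boxed partitions whose height is within $\delta n$ of $nH_\flat(\cdot/n)$ everywhere outside $nO$. Apply Corollary 9(b) on $O$. Apply Corollary 9(a) on the finitely many polyhedra in $R\setminus\overline O$ on which $H_\flat$ is affine; there $s=0$. The $O(n^{d-1})$ sites on their boundaries are negligible.

The count is at most $\exp(n^d(s_*|O|+o(1)))$ as $n\to\infty$ and then $\delta\to0$. By the first claim, for small $\delta$ this is at most $e^{-\delta n^d}B_d(n)$. ∎

## 7. Dependence on the dimension: proof of Theorem 4

Let $\tau_D(\nu)=|\nu|_1\,s(\nu/|\nu|_1)$ on $\mathbb R^D_{\ge0}$. It is symmetric, concave, homogeneous and nonnegative. Hence it is superadditive, and so nondecreasing in each coordinate. By (3) and (4),
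$$A_d=\{x\ge0:\ \nu\cdot x<\tau_D(\nu)\text{ for some }\nu\in(0,\infty)^D\}.\tag{14}$$

For $\nu\in(0,\infty)^d$, let $T_m(\nu,\delta)$ count the nonincreasing arrays $\pi:\{0,\dots,m-1\}^d\to\mathbb Z$ with $|\pi(z)+\nu\cdot z|\le\delta m$.

**Lemma 11.** As $m\to\infty$ and then $\delta\to0$, we have $m^{-d}\log T_m(\nu,\delta)=\tau_D(\nu,1)+o(1)$.

*Proof.* Let $\ell(z,t)=(\nu\cdot z+t)/(1+|\nu|_1)$. The relation $\{h<0\}=\{(z,t):t<\pi(z)\}$ matches height functions within $O(\delta m)$ of $\ell$ with nonincreasing arrays on $\mathbb Z^d$ within $O(\delta m)$ of $-\nu\cdot z$.

The part of $\{\ell=0\}$ above $(0,1)^d$ projects along $\mathbf 1$ onto a parallelepiped $\Omega$, by $z\mapsto z+(\nu\cdot z)(1,\dots,1)$. Its volume is $1+|\nu|_1$, so $s(\nabla\ell)|\Omega|=\tau_D(\nu,1)$.

For the lower bound, apply Lemma 7 to $\ell$ on a slightly smaller parallelepiped, with $\varepsilon$ small. The resulting down-sets differ only above $\{0,\dots,m-1\}^d$. So they give distinct arrays there.

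For the upper bound, extend an array to $\mathbb Z^d$ by taking at $z$ the maximum of $\lfloor-\nu\cdot z-\delta m\rfloor$ and all given values $\pi(w)$ with $w\ge z$. The extension is nonincreasing and within $\delta m+1$ of $-\nu\cdot z$. For small $\delta$, the array is determined by the restriction of its height function to $m$ times a slightly larger parallelepiped. Apply Corollary 9(a). ∎

Slicing an array along $z_1$, and shifting each slice by an integer, gives $T_m(\nu,\delta)\le T_m((\nu_2,\dots,\nu_d),2\delta)^m$ for large $m$. Hence, for $D\ge3$,
$$\tau_D(\nu_1,\dots,\nu_D)\le\tau_{D-1}(\nu_2,\dots,\nu_D).\tag{15}$$

**Proof of (a).** By (14) and (15), $(0,x)\in A_d$ implies $x\in A_{d-1}$.

Conversely, suppose $(\nu,1)\cdot x<\tau_d(\nu,1)$ with $\nu\in(0,\infty)^{d-1}$. Put $\nu'_i=\lceil(\nu_i+2\delta)m\rceil/m$. Choose $\delta$ small and then $m$ large, so that
$$(\nu',1)\cdot x<\beta:=m^{1-d}\log T_m(\nu,\delta).$$

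Tile $\mathbb Z^{d-1}$ by blocks of side $m$. For each block $j$ choose any array $\pi_j$ counted by $T_m(\nu,\delta)$, and set $\pi(mj+w)=\pi_j(w)-m\nu'\cdot j$. The extra drop of at least $2\delta m$ between blocks makes $\pi$ nonincreasing. It stays within a constant $C=C(m)$ of $-\nu'\cdot z$.

Stack independent such arrays, lowering each successive one by an integer $T\ge2C$. Lemma 11 gives $\tau_D(T,\nu',1)\ge\beta$. By (14), $(0,x)\in A_d$. ∎

**Proof of (b).** By (6) and Stirling's formula, $\liminf_d c_d\ge e\log2$, as was known from [DPSTT, Y]. For the upper bound we use the following result.

> **Theorem** (Falgas-Ravry, Räty and Tomon [FRT, Theorem 1.1]). There is an absolute constant $C$ such that, for all $k,n\ge2$, the number of antichains of $\{0,\dots,n-1\}^k$ is at most $2^{(1+C(\log k)^3/k)w}$. Here $w$ is the width, which equals the size of the middle level.

Put $t_k=\tau_k(1,\dots,1)$, and take $D=k$ in Section 6, so that $s_*=t_k/k$. Antichains are in bijection with down-sets. The integer points of a level hyperplane project bijectively onto a coset of an index-$k$ sublattice, so $w\sim|O|n^{k-1}/k$ as $n\to\infty$. Applying (12) to $H_\flat$ now gives
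$$t_k\le\big(1+C(\log k)^3/k\big)\log2.\tag{16}$$

Fix $k\ge2$ and let $D\ge k$. Take $x\in A_d$, with a witness $\nu$ as in (14). Let $\nu_{(k)}$ be the $k$-th smallest coordinate of $\nu$. By (15), symmetry and monotonicity,
$$\nu\cdot x<\tau_D(\nu)\le\nu_{(k)}t_k.$$
At least $r=D-k+1$ coordinates of $\nu$ are at least $\nu_{(k)}$. So the $r$ smallest coordinates of $x$ have sum less than $t_k$.

Let $\mu=\min_i x_i$. By (5), $\mu<e^{-(\rho(x)-\mu)}\le1$. Thus each of the other $k-1$ coordinates is at most $1+\log(1/\mu)$. Since $(1+\log(1/\mu))^{k-1}\le C_k\mu^{-1/2}$ on $(0,1)$,
$$V\le\binom D{k-1}C_k\,r\int_{z\in\mathbb R_{\ge0}^r,\ \sum z_i<t_k}z_1^{-1/2}\,dz=\binom D{k-1}C_k\,r\,\frac{\sqrt\pi\;t_k^{\,r-1/2}}{\Gamma(r+1/2)}.$$
By Stirling's formula, $\limsup_d DV^{1/D}\le e\,t_k$. Letting $k\to\infty$ and using (16) gives $\limsup_d c_d\le e\log2$. ∎
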